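\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\hC{\widehat{\mathbb{C}}}
\def\D{\mathbb{D}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\cL{\mathcal{L}}
\def\w{\omega}
\def\eps{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\title{Loewner hulls driven by complex Brownian motion are curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

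\begin{abstract}
We study the Loewner equation driven by a complex Brownian motion that is neither real nor purely imaginary. This includes SLE$_\kappa$ for every non-real $\kappa$. We show that the hull at a given time is almost surely locally connected, hence is the image of a continuous curve, and that the components of its complement are H\"older domains. Away from one phase boundary, local connectivity holds at all times simultaneously. We also determine the Hausdorff dimension of the trace, and we prove the conjecture of Gwynne and Pfeffer that there is no dense phase.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\lambda:[0,\infty)\to\C$ be continuous with $\lambda(0)=0$. For $z\neq0$ the Loewner equation
\begin{equation}\label{e:LE}
\partial_tg_t(z)=\frac{2}{g_t(z)-\lambda(t)},\qquad g_0(z)=z,
\end{equation}
has a unique solution up to the time $T_z\in(0,\infty]$ at which $f_t(z):=g_t(z)-\lambda(t)$ reaches $0$. Put $T_0=0$. The left and right hulls are the compact sets
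$$L_t=\{z\in\C:T_z\le t\},\qquad R_t=\C\setminus f_t(\C\setminus L_t).$$

For real $\lambda$, the set $L_t$ is the usual hull together with its mirror image, and it is known to come from a curve in two basic situations. The first is when the $1/2$-H\"older norm of $\lambda$ is less than $4$ (\cite{MR}, \cite{Lind}). The second is SLE$_\kappa$, where $\lambda=\sqrt\kappa B$ for a real Brownian motion $B$ (\cite{RS}, and \cite{LSW} for $\kappa=8$). Rohde and Schramm also proved that the complement of an SLE$_\kappa$ hull is a H\"older domain when $\kappa\ne4$. Beffara \cite{Bef} proved that the curve has dimension $\min(2,1+\kappa/8)$.

Complex driving functions first appeared in unpublished work of Rohde and Schramm, whose aim was to understand SLE$_\kappa$ for complex $\kappa$; see the account in \cite{GP}. Tran \cite{Tran} treated the first situation: a complex $\lambda$ of small $1/2$-H\"older norm produces a quasi-arc. Other deterministic driving functions were studied in \cite{LU} and \cite{Bru}. This paper treats the second situation. In the theorems below,
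\begin{quote}
\emph{$\lambda$ is a Brownian motion in $\C=\R^2$ with covariance matrix $\Sigma$, and neither $\re\lambda$ nor $\im\lambda$ is identically zero.}
\end{quote}
The matrix $\Sigma$ may have rank one, so $\lambda=\sqrt\kappa B$ with $\kappa\in\C\setminus\R$ is allowed.

Gwynne and Pfeffer \cite{GP} showed that these hulls are very different from those of ordinary SLE. They disconnect open sets from infinity before absorbing them, and they grow in distant places during a short time. For this reason no curve is expected to generate them in the order of time \cite[Remark 1.11]{GP}. Two questions remain natural. Is the set $L_t$ still a curve? And what is its dimension?

\begin{thm}\label{t:curve}
There is $h=h(\Sigma)>0$ such that for every $t>0$ the following holds almost surely.
\begin{enumerate}[(i)]
\item Every component of $\hC\setminus L_t$ is the image of $\D$ under a conformal map that is $h$-H\"older continuous for the spherical metric. In particular, the outer boundary of $L_t$ is a H\"older curve.
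\item $L_t$ is locally connected. Hence $L_t$ is the image of a continuous map $[0,1]\to\C$.
\end{enumerate}
\end{thm}

The other results involve an eigenvalue problem on the circle. Let
$$\kappa=\E[\lambda(1)^2],\quad \kappa_*=\E|\lambda(1)|^2,\quad k(\theta)=\kappa e^{-2i\theta},\quad \nu(\theta)=2e^{-2i\theta}-k(\theta)/2,$$
and for $p,q\in\R$ let
\begin{equation}\label{e:A}
A_{p,q}=\frac{\kappa_*-\re k}{4}\,\partial_\theta^2+\Big(\im\nu+\frac q2\im k\Big)\partial_\theta+q^2\,\frac{\kappa_*+\re k}{4}+q\re\nu-2p\cos2\theta .
\end{equation}
We will see that there is exactly one number $\Lambda(p,q)$ for which $A_{p,q}\phi=\Lambda(p,q)\phi$ has a smooth positive $2\pi$-periodic solution, and that $\Lambda$ is real-analytic. Define
$$\chi_1=\partial_q\Lambda(0,0),\qquad \chi_2=(\partial_q-\partial_p)\Lambda(0,0),\qquad \alpha=\max\{p:\Lambda(p,-p)=0\}.$$
The numbers $\chi_1$ and $\chi_2$ are the integrals called (I) and (II) in \cite{GP}. The conditions $\chi_1=0$ and $\chi_2=0$ play the roles of $\kappa=4$ and $\kappa=8$.

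\begin{thm}\label{t:all}
If $\chi_2\ne0$, then almost surely $L_t$ is locally connected for all $t\ge0$.
\end{thm}

Define the \emph{trace} $\Gamma_t$ to be the closure of $\bigcup_{s\le t}\partial L_s$. For ordinary SLE this is the curve up to time $t$ together with its mirror image.

\begin{thm}\label{t:dim}
We have $0\le\alpha<1$, and $\alpha>0$ if and only if $\chi_2>0$. Almost surely,
$$\dim_H\Gamma_t=2-\alpha\quad\text{for all }t>0.$$
If $\chi_1\ge0$, then $L_t=\Gamma_t$, so $\dim_HL_t=2-\alpha$, and this number lies in $(1,2)$.
\end{thm}

In \cite{GP} four possible phases are defined, according to the almost sure fate of a fixed point $z\ne0$. The phase is \emph{thin} if $z\notin\overline{\bigcup_tL_t}$, and \emph{dense} if $z$ belongs to this closure but $T_z=\infty$. If $T_z<\infty$, the phase is \emph{hitting} when $z\in\overline{\bigcup_{t<T_z}L_t}$, and \emph{swallowing} otherwise. It is proved there that the phase is thin if $\chi_1\ge0$ and $\chi_2>0$, swallowing if $\chi_1<0<\chi_2$, hitting if $\chi_1,\chi_2<0$, and dense if $\chi_2<0\le\chi_1$. The authors expected the last case to be empty, and they left the case $\chi_2=0$ open unless $\Sigma$ is diagonal.

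\begin{corollary}\label{c:phases}
We always have $\chi_1<\chi_2$. The phase is thin if $\chi_1\ge0$, swallowing if $\chi_1<0<\chi_2$, and hitting if $\chi_2\le0$. There is no dense phase.
\end{corollary}

\begin{remark}
The curve in Theorem \ref{t:curve} is not claimed to be parametrized by Loewner time. By duality the theorem also holds for $R_t$. It has no exceptional parameter, whereas we do not know whether Theorem \ref{t:all} holds when $\chi_2=0$.
\end{remark}

\begin{remark}
We do not have a closed formula for $\alpha$. In the excluded real case $\kappa_*=\kappa\in(0,8)$, the function $(\sin\theta)^{(8-\kappa)^2/(8\kappa)}$ on $(0,\pi)$ is annihilated by $A_{p,-p}$ for $p=1-\kappa/8$. This agrees with Beffara's formula.
\end{remark}

The proofs rest on the following ideas. The method of \cite{RS} estimates $f_t^{-1}$ on a half-plane. Here $f_t^{-1}$ is defined on the complement of $R_t$, which is as irregular as $L_t$. So we work with the hyperbolic distance between two fixed points in the complement of $L_t$. Roughly speaking, this distance grows only when the singularity of \eqref{e:LE} comes close to the geodesic between the points. Each such approach gives the hull a definite chance of disconnecting them. Thus the distance has an exponential tail on the event that it is finite. In this way the disconnection discovered in \cite{GP} becomes the source of regularity.

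For the dimension we use one-point martingales of the kind introduced in \cite{RS}, and build a Frostman measure from them, in the spirit of \cite{SZ} and \cite{LS}. The difficult step in \cite{Bef} is a two-point estimate. We avoid it by integrating over the second point first. The resulting integral has a deterministic bound, because $f_t$ is injective.

Section \ref{s:lemmas} collects deterministic facts. Theorem \ref{t:dim} and Corollary \ref{c:phases} are proved in Section \ref{s:point}. Section \ref{s:cut} constructs driving functions that disconnect two points. Theorems \ref{t:curve} and \ref{t:all} are proved in Sections \ref{s:fixed} and \ref{s:all}.

\section{Three lemmas}\label{s:lemmas}

In this section $\lambda$ is any continuous function with $\lambda(0)=0$. Write $\Omega_t=\hC\setminus L_t$. Let $f_{s,t}$, $L_{s,t}$, $R_{s,t}$ be the map and the hulls at time $t-s$ for the driving function $\lambda(s+\cdot)-\lambda(s)$. We use the following standard properties (see \cite{Tran}, \cite{GP}).
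\begin{enumerate}[(i)]
\item The map $f_t:\Omega_t\to\hC\setminus R_t$ is conformal, and $f_t(z)=z-\lambda(t)+2t/z+O(z^{-2})$ at $\infty$. By the area theorem, $L_t$ and $R_t$ each contain a point of modulus at least $\sqrt{2t}$.
\item (Concatenation) For $s\le t$ we have $f_s(\Omega_t)=\hC\setminus(R_s\cup L_{s,t})$ and $f_t=f_{s,t}\circ f_s$.
\item (Duality) The map $z\mapsto if_t^{-1}(-iz)$ is the time $t$ map for the driving function $s\mapsto i(\lambda(t-s)-\lambda(t))$. Its left hull is $iR_t$.
\end{enumerate}
Let $\osc(s,t)$ be the larger of $\sqrt{t-s}$ and $\max_{[s,t]}|\lambda-\lambda(s)|$. If $|z|>4\osc(s,t)$, then \eqref{e:LE} shows that $z\notin L_{s,t}$ and $|f_{s,t}(z)-z|\le2\osc(s,t)$. The same holds for the inverse map, by duality. Therefore
\begin{equation}\label{e:size}
L_{s,t}\subset\overline B(0,4\osc(s,t)),\qquad |f_{s,t}(z)-z|\le8\osc(s,t)\quad\text{for all }z\notin L_{s,t}.
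\end{equation}

The first lemma is known (see \cite{GP}). We include a short proof.

\begin{lemma}\label{l:conn}
$L_t$ and $R_t$ are connected and contain $0$. Hence for $t>0$ every component of $\Omega_t$ is conformally equivalent to $\D$.
\end{lemma}
\begin{proof}
If $L_t$ is disconnected, there is a bounded open set $G$ meeting $L_t$ with $0\notin\overline G$ and $\partial G\subset\Omega_t$. Let $s=\min_{\overline G}T_z\le t$. For $u<s$ the map $f_u$ has no zero in $\overline G$, so $\min_{\overline G}|f_u|=\min_{\partial G}|f_u|$. As $u\uparrow s$ the left side tends to $0$ and the right side does not, a contradiction. For $R_t$ use duality.
\end{proof}

For $t<T_z$ define
$$Y_t(z)=\Big|\frac{f_t'(z)}{f_t(z)}\Big|,\qquad S_t(z)=\int_0^t\frac{du}{|f_u(z)|^2},\qquad J_t(z)=\sup_{u\le t}Y_u(z)+\int_0^tY_u(z)\,dS_u(z),$$
and let $J(z)=\sup_{t<T_z}J_t(z)$.

\begin{lemma}\label{l:lin}
Let $t<T_z$.
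\begin{enumerate}[(i)]
\item $\dist(z,L_t)\le4/Y_t(z)$.
\item If $0<|w-z|J_t(z)\le1/20$, then $t<T_w$, and for $u\le t$,
$$\frac12\le\Big|\frac{f_u(w)-f_u(z)}{(w-z)f'_u(z)}\Big|\le2,\qquad\Big|\frac{f_u(w)}{f_u(z)}-1\Big|\le\frac1{10}.$$
In particular, $T_w=T_z$ if $|w-z|J(z)\le1/20$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $f_t$ omits $0$, (i) is the Koebe one-quarter theorem. For (ii), put $\xi_u=f_u(w)/f_u(z)-1$. Then
$$\partial_u\log\frac{f_u(w)-f_u(z)}{(w-z)f'_u(z)}=\frac{2\xi_u}{(1+\xi_u)f_u(z)^2}.$$
As long as the first pair of inequalities holds, $|\xi_u|\le2|w-z|Y_u(z)\le1/10$. The logarithm then has modulus at most $5|w-z|J_t(z)\le1/4<\log2$. So the inequalities persist up to time $t$.
\end{proof}

\begin{lemma}\label{l:GH}
There is an absolute constant $C_0\ge1$ with the following property. Let $D\subset\hC$ be conformally equivalent to $\D$ and let $b\in\C\setminus D$. Let $\gamma$ be the hyperbolic geodesic from $x\ne\infty$ to $y$ in $D$, and let $\sigma$ be any path from $x$ to $y$ in $D$. Then
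\begin{enumerate}[(i)]
\item $\dist(b,\sigma)\le C_0\dist(b,\gamma)$;
\item if $\diam\sigma\le|x-b|/C_0$, then $\diam\gamma\le C_0\diam\sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $\iota(z)=1/(z-b)$ sends $D$ to a simply connected domain in $\C$. The Gehring--Hayman theorem \cite[Section 4.6]{Pom} gives $\diam\iota(\gamma)\le C\diam\iota(\sigma)$ with an absolute $C\ge1$. Hence $\max_\gamma|\iota|\le(1+2C)\max_\sigma|\iota|$, which is (i). For (ii), scale so that $|x-b|=1$ and take $C_0=16C$. Then $\diam\iota(\gamma)\le4C\diam\sigma\le1/2$, and so $\diam\gamma\le16C\diam\sigma$.
\end{proof}

\section{The flow of a single point}\label{s:point}

Now let $\lambda$ be the Brownian motion of the Introduction, with filtration $(\cF_t)$. Constants $c,C>0$ may depend on $\Sigma$ and may change from line to line. Our assumption on $\Sigma$ allows us to fix a unit vector
$$\w\text{ in the range of }\Sigma\text{ with }\w^2\notin\R.$$
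The last condition says that the vector field $2/z$ is transversal to the line $\w\R$. We first study $\Lambda$, and then prove the upper and lower bounds on the dimension.

\subsection{The principal eigenvalue}
Let $\Delta_\Sigma=\sum\Sigma_{ij}\partial_i\partial_j$, regard $2/z$ as a vector in $\R^2$, and put
$$\cL_p=\tfrac12\Delta_\Sigma+\tfrac2z\cdot\nabla-p\re\tfrac{2}{z^2}.$$
By It\^o's formula,
$$d\log f_t=(2-\kappa/2)f_t^{-2}\,dt-f_t^{-1}\,d\lambda,\qquad d\log f_t'=-2f_t^{-2}\,dt.$$
So in the clock $S$, the triple $(\arg f,\log|f|,\log|f'|)$ is a diffusion whose coefficients are smooth periodic functions of $\arg f$. In particular $S_t(z)\to\infty$ as $t\uparrow T_z$. These formulas also give
$$\cL_p\big(|z|^q\phi(\arg z)\big)=|z|^{q-2}(A_{p,q}\phi)(\arg z).$$

\begin{lemma}\label{l:eig}
\begin{enumerate}[(i)]
\item $\Lambda(p,q)$ is well defined and real-analytic. The positive eigenfunction $\phi_{p,q}$ with mean one depends continuously on $(p,q)$ in the uniform norm.
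\item $\Lambda$ is strictly convex.
\item $\Lambda(0,0)=\Lambda(2,0)=0$ and $\Lambda(1,-1)>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The operator $A_{p,q}$ generates the semigroup $P_s\psi(\theta)=\E[\,|f'|^p|f|^q\psi(\arg f)]$, where the flow starts at $e^{i\theta}$ and is stopped when $S=s$. If $\Sigma$ is invertible, $A_{p,q}$ is elliptic. Otherwise its leading coefficient is $\frac{\kappa_*}2\sin^2(\theta-\arg\w)$. At both zeros of this function the first order coefficient equals $-2\im\w^2\ne0$. So the parabolic H\"ormander condition holds, and the drift crosses both zeros in the same direction.

In either case $P_s$ has a smooth kernel, and by the support theorem $P_s\psi>0$ for every continuous $\psi\ge0$, $\psi\not\equiv0$. By the Krein--Rutman theorem, the spectral radius $e^{\Lambda(p,q)}$ of $P_1$ is a simple isolated eigenvalue with a positive eigenfunction. This eigenfunction is smooth, and by simplicity it is an eigenfunction of $A_{p,q}$. Since $P_1$ is an entire function of $(p,q)$, the eigenvalue and the eigenfunction are analytic in $(p,q)$.

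The adjoint $A_{p,q}^*$ is an operator of the same type, so it has a positive eigenfunction $\phi^*_{p,q}$. Integration against $\phi^*_{p,q}$ shows that the two eigenvalues agree and that $\Lambda(p,q)$ is unique. It also shows the following: if $\psi>0$ and $A_{p,q}\psi\le\mu\psi$, with strict inequality somewhere, then $\Lambda(p,q)<\mu$.

(ii) Let $(p,q)$ be the midpoint of $(p_0,q_0)$ and $(p_1,q_1)$. Put $G_j=|z|^{q_j}\phi_{p_j,q_j}(\arg z)$, $G=\sqrt{G_0G_1}$ and $H=\log(G_0/G_1)$. Then
$$\frac{\cL_pG}{G}=\frac{\Lambda(p_0,q_0)+\Lambda(p_1,q_1)}{2|z|^2}-\frac18\,\nabla H\cdot\Sigma\nabla H .$$
This gives strict midpoint convexity unless $\Sigma\nabla H\equiv0$. In that case $H$ is constant on each line parallel to $\w$ that misses $0$. Going to infinity along these lines, we find that $q_0=q_1$ and that $H$ is constant. Then $(p_0-p_1)\cos2\theta$ is constant, so $p_0=p_1$.

(iii) Clearly $A_{0,0}1=0$. The adjoint of $\cL_p$ with respect to area is
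$$\cL_p^*=\tfrac12\Delta_\Sigma-\tfrac2z\cdot\nabla+(2-p)\re\tfrac2{z^2},$$
and $A_{p,q}^*1=|z|^{q+2}\cL_p^*|z|^{-q}$. We have $\cL_2^*1=0$. Also $\cL_1^*|z|=\frac12\Delta_\Sigma|z|$, which is nonnegative and not identically zero. Now integrate against $\phi_{2,0}$ and $\phi_{1,-1}$.
\end{proof}

Normalize $\phi^*_{0,0}$ to be the stationary density of $\arg f$. Differentiating the eigenvalue equation gives $\chi_1=\int\re\nu\;\phi_{0,0}^*$ and $\chi_2=\int(\re\nu+2\cos2\theta)\,\phi_{0,0}^*$, which are the integrals of \cite{GP}.

The strictly convex function $p\mapsto\Lambda(p,-p)$ vanishes at $0$ with derivative $-\chi_2$, and it is positive at $1$. So $0\le\alpha<1$, and $\alpha>0$ exactly when $\chi_2>0$. Since $\Lambda(0,0)=\Lambda(2,0)$, strict convexity also gives
\begin{equation}\label{e:chi}
\chi_2-\chi_1=-\partial_p\Lambda(0,0)>0.
\end{equation}
Finally,
$$M^{p,q}_t(z)=|f_t'(z)|^p\,|f_t(z)|^q\,\phi_{p,q}(\arg f_t(z))\,e^{-\Lambda(p,q)S_t(z)}$$
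is a positive martingale in the clock $S$. Note that $M^{\alpha,-\alpha}$ is comparable to $Y^\alpha$.

\subsection{The upper bound}
For $y\ge1/|z|$, let $\tau_z$ be the first time that $Y_t(z)=y$, or $T_z$ if there is none.

\begin{lemma}\label{l:one}
We have
$$\P(\tau_z<T_z)\le C(y|z|)^{-\alpha},\qquad\E\int_0^{\tau_z}Y\,dS\le Cy(y|z|)^{-\alpha},\qquad \P(J(z)>2y)\le C(y|z|)^{-\alpha}.$$
\end{lemma}
\begin{proof}
The first bound is the maximal inequality for $M^{\alpha,-\alpha}$. With $\phi=\phi_{1,-1}(\arg f)$, the process $Y\phi-\Lambda(1,-1)\int Y\phi\,dS$ is a martingale in the clock $S$. Stop it at the first time $\tau$ when $Y=y$ or $S=s$. Since $\Lambda(1,-1)>0$,
$$\E\int_0^\tau Y\,dS\le C\,\E Y_\tau\le Cy^{1-\alpha}\,\E Y_\tau^\alpha\le Cy^{1-\alpha}|z|^{-\alpha}.$$
Let $s\to\infty$. The third bound follows from the first two by Markov's inequality.
\end{proof}

If $B(z,\eps)$ meets some $\Gamma_t$, then it meets some $\partial L_s$, so $w\mapsto T_w$ is not constant on it. By Lemma \ref{l:lin}(ii) this forces $J(z)>1/(20\eps)$, which has probability at most $C(\eps/|z|)^\alpha$. The usual covering argument now shows that almost surely $\dim_H\Gamma_t\le2-\alpha$ for all $t$.

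\subsection{Proof of Theorem \ref{t:dim} and Corollary \ref{c:phases}}
Let $Q=\{1\le|z|\le2\}$ and $y>1$. For $z\in Q$, let $\P^z$ be the law of the flow of $z$, in the clock $S$, weighted by the martingale $M^{\alpha,-\alpha}/M_0^{\alpha,-\alpha}$. Under $\P^z$, each ratio $M^{p,q}/M^{\alpha,-\alpha}$ is a positive martingale.

Let $(\Lambda_p,\Lambda_q)$ be the gradient of $\Lambda$ at $(\alpha,-\alpha)$. Since $\alpha$ is the largest root, $\Lambda_p\ge\Lambda_q$, with strict inequality if $\alpha>0$. By strict convexity,
$$0=\Lambda(2,0)>(2-\alpha)\Lambda_p+\alpha\Lambda_q\ge2\Lambda_q.$$
We draw three conclusions, uniformly in $z\in Q$.

(a) For small $\eta>0$ we have $\Lambda(\alpha,\eta-\alpha)<0$. Apply the maximal inequality to the corresponding ratio. With $\P^z$-probability tending to $1$ as $K\to\infty$, we get $|f|\le Ke^{-S/K}$ at all times. On this event $T_z=\int|f|^2dS\le K^3$.

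(b) $\P^z(\tau_z<T_z)=1$. Indeed, let $p>\alpha$, so that $\Lambda(p,-p)>0$, and put $\psi=\phi_{p,-p}/\phi_{\alpha,-\alpha}$. The martingale $Y^{p-\alpha}\psi(\arg f)e^{-\Lambda(p,-p)S}$ is bounded up to $\tau_z$, and it tends to $0$ if $\tau_z=T_z$. Hence
$$\P^z(\tau_z<T_z)\ge(y|z|)^{\alpha-p}\min\psi/\max\psi.$$
The right side tends to $1$ as $p\downarrow\alpha$.

(c) Suppose $\alpha>0$, and fix $m>0$ with $m(\Lambda_p-\Lambda_q)+\Lambda_q>0$. For small $\eta>0$ we have $\Lambda(\alpha-m\eta,-\alpha+m\eta-\eta)<0$, and the corresponding ratio is at least $c(Y^m|f|)^{-\eta}$. So with $\P^z$-probability tending to $1$ as $K\to\infty$, we have $Y^m|f|\ge1/K$ at all times.

Suppose first that $\alpha=0$, that is, $\chi_2\le0$. Then $\P^z=\P$. By (a), (b) and Lemma \ref{l:lin}(i), almost surely $T_z<\infty$ and $\dist(z,L_t)\to0$ as $t\uparrow T_z$. This is the hitting phase. Together with \eqref{e:chi} and the results of \cite{GP} quoted in the Introduction, this proves Corollary \ref{c:phases}. Moreover $z\in\Gamma_{T_z}$, so for large $t$ the set $\Gamma_t$ has positive area with positive probability.

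Now suppose that $\alpha>0$, fix $0<\beta<2-\alpha$, and take $K$ large. Let $W_t$ be the set of $w\in Q\setminus L_t$ such that
$$|f_u(w)|\le K\quad\text{and}\quad Y_u(w)^m|f_u(w)|\ge1/K\qquad\text{for all }u\le t.$$
Let $E_z$ be the event that $\tau_z\le K^3$ and $z\in W_{\tau_z}$. By (a)--(c), $\P^z(E_z)\ge1/2$. Undoing the change of measure gives $cy^{-\alpha}\le\P(E_z)\le Cy^{-\alpha}$. So the random measure $\mu_y=y^\alpha1_{E_z}\,dA(z)$ on $Q$ has expected mass at least $c$.

The main point is a deterministic estimate. Since $f_t$ is injective, for every $\eps\in(0,1)$ and every $t$,
$$\int_{W_t}Y_t^{2-\eps}\,dA\le\int_{W_t}\frac{|f_t'|^2}{|f_t|^2}\,(K|f_t|)^{\eps/m}\,dA\le K^{\eps/m}\int_{|u|\le K}|u|^{\eps/m-2}\,dA(u)<\infty .$$
Take $\eps$ small. Since $\beta<2-\alpha$, H\"older's inequality gives
\begin{equation}\label{e:area}
\int_{W_t}Y_t(w)^\alpha\,|z-w|^{-\beta}\,dA(w)\le C\qquad\text{for all }z\text{ and }t.
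\end{equation}
The maximal inequality for $M^{\alpha,-\alpha}(w)$, started at time $\tau_z$, shows that on $E_z$,
$$\P(E_w\cap\{\tau_w\ge\tau_z\}\mid\cF_{\tau_z})\le Cy^{-\alpha}\,Y_{\tau_z}(w)^\alpha\,1_{\{w\in W_{\tau_z}\}}.$$
By the symmetry between $z$ and $w$, and by \eqref{e:area},
$$\E\iint\frac{d\mu_y(z)\,d\mu_y(w)}{|z-w|^\beta}\le Cy^\alpha\int_Q\P(E_z)\,dA(z)\le C.$$
This also bounds the second moment of the mass. Hence, with positive probability, there are $y_n\to\infty$ along which the masses are bounded below and the energies are bounded above. By Lemma \ref{l:lin}(i), $\mu_y$ is supported within distance $4/y$ of $\Gamma_{K^3}$. A weak limit is therefore a nonzero measure on $\Gamma_{K^3}$ of finite $\beta$-energy, and $\dim_H\Gamma_{K^3}\ge\beta$.

In both cases, for each $\beta<2-\alpha$ the event $\{\dim_H\Gamma_t\ge\beta\}$ has positive probability for some $t$. By scaling, its probability does not depend on $t$. These events decrease as $t\downarrow0$, so they have probability one by Blumenthal's law. Finally, if $\chi_1\ge0$, then $\alpha>0$ by \eqref{e:chi} and the phase is thin. Thus $L_t$ has zero area, and $L_t=\partial L_t=\Gamma_t$. \qed

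\section{Driving functions that disconnect two points}\label{s:cut}

A \emph{tube} is an open ball, for the uniform norm on driving functions $[0,T]\to\C$, whose center takes values in the line $\w\R$. Every tube has positive probability for our Brownian motion. In this section we do the following.
\begin{enumerate}[(i)]
\item Describe a class of limiting evolutions that can be computed by hand.
\item Find a tube that separates two given small balls.
\item Show that two points whose geodesic passes near $0$ can be disconnected by following two tubes in succession.
\end{enumerate}
The mechanism behind (ii) is a left hull crossing an earlier right hull, an idea that we take from \cite{GP}.

\subsection{Jumps and waits}
A \emph{jump} by $m\in\R$ moves each point $z$ along a segment to $z-m\w$. A \emph{wait} of length $T$ moves $z$ along the flow $\dot z=2/z$ to $\sqrt{z^2+4T}$. A \emph{program} $\Pi$ is a finite sequence of jumps and waits. Its hull $L^\Pi$ is the set of points whose trajectory meets $0$. This set is compact and has zero area. The final position defines a conformal map $F:\hC\setminus L^\Pi\to\hC\setminus R^\Pi$.

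Encode $\Pi$ by a piecewise linear path $(t(\xi),\ell(\xi))\in[0,\infty)\times\w\R$, $0\le\xi\le1$, starting at $(0,0)$. Here $t$ increases during the waits and $\ell$ moves during the jumps. We say that driving functions $\lambda_n$ on $[0,t(1)+\eps_n]$ \emph{approximate} $\Pi$ if $\eps_n\downarrow0$ and $\lambda_n(t(\xi)+\eps_n\xi)\to\ell(\xi)$ uniformly. If a property holds for large $n$ along every such sequence, then it holds for all driving functions in some tube.

\begin{lemma}\label{l:approx}
Let $\lambda_n$ approximate $\Pi$, and let $f^n,L^n,R^n$ be the final maps and hulls. Then $f^n\to F$ locally uniformly in $\hC\setminus L^\Pi$. Also $L^n\to L^\Pi$ and $R^n\to R^\Pi$ in the Hausdorff metric.
\end{lemma}
\begin{proof}
In the variable $\xi$, equation \eqref{e:LE} reads $dg/d\xi=2(t'(\xi)+\eps_n)/(g-\ell(\xi)+o(1))$. By continuous dependence, whole trajectories converge, locally uniformly off $L^\Pi$. In particular $\limsup L^n\subset L^\Pi$.

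Suppose that $v\in L^\Pi$ and that $B(v,2\eta)$ misses $L^n$ for infinitely many $n$. For these $n$, all the intermediate maps $f^n_s$ are univalent and zero-free on this ball. By Koebe distortion, $|f_s^n(u)|\ge c|f_s^n(u')|$ for all $u,u'\in B(v,\eta)$. Fix $u'\notin L^\Pi$ and let $n\to\infty$. We find that the trajectories of all $u\in B(v,\eta)\setminus L^\Pi$ stay a fixed distance away from $0$. Letting $u\to v$ contradicts $v\in L^\Pi$. The statement on $R^n$ follows by duality, with $i\w$ in place of $\w$.
\end{proof}

\subsection{Two constructions}

\begin{lemma}\label{l:sep}
Let $u\in\C\setminus\{0\}$ and $v\in\hC\setminus\{0,u\}$. There are neighborhoods of $u$ and $v$, and a tube, such that for each driving function in the tube, the final left hull meets every path between the two neighborhoods.
\end{lemma}
\begin{proof}
By reflection we may assume $0<\arg\w<\pi/2$. We build a program. If $v=\infty$, the conditions on $v$ below are omitted.

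A short wait moves both points off the line $\w\R$, so that a jump does not hit them. By a jump we can give the first point any argument modulo $\pi$ other than $\arg\w$. Choose it so that the new positions $u_0,v_0$ satisfy $\re u_0^2<0<\im u_0^2$ and $v_0\notin i\R$. Next wait for a long time $T$. Both points survive. Their positions are $u_T,v_T$, with
$$\pm u_T=2\sqrt T+\frac{u_0^2}{4\sqrt T}+O(T^{-3/2}).$$
Let $\Delta_m$ be the open triangle with vertices $0$, $m\re\w$, $m\w$. For large $T$, the point $u_T$ lies in $\Delta_m$ for some $m$ with $|m|\re\w<2\sqrt T$.

By transversality, $v_T\in\w\R$ only for isolated values of $T$. If $\re u_T=\re v_T$ on an interval of large values of $T$, then differentiation gives $|u_T|=|v_T|$, so $v_T=\overline{u_T}$. We may therefore fix $T$ such that $v_T\notin\w\R$, and either $\re v_T\ne\re u_T$ or $v_T=\overline{u_T}$. Then we can choose $m$, with $|m|\re\w<2\sqrt T$, such that exactly one of $u_T,v_T$ lies in $\Delta_m$ and neither has real part $m\re\w$. End the program with a jump by $m$ and a wait of length $m^2$.

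Let $\lambda_n$ approximate this program. Let $[s_0,s]$ be the time interval corresponding to the long wait, and let $s_1$ be the final time. A path in $\Omega_{s_1}$ is mapped by $f_s$ to a path that avoids $R_{s_0,s}\cup L_{s,s_1}$. These two sets are connected and contain $0$. By Lemma \ref{l:approx} they converge, respectively, to the segment and the tree
$$I=[-2\sqrt T,2\sqrt T],\qquad I'=[0,m\w]\cup\big(m\w+i[-2|m|,2|m|]\big).$$
Neither $u_T$ nor $v_T$ lies on $I\cup I'$.

Suppose that $f_s$ maps a path in $\Omega_{s_1}$ to $\sigma$, and that $n$ is large. Close to $R_{s_0,s}$ there is an arc avoiding $\sigma$ that runs from $0$ past the point $m\re\w$, inside a thin simply connected neighborhood of $I$. Close to $L_{s,s_1}$ there is a similar arc inside a thin simply connected neighborhood of $I'$. They cross a small square around $m\re\w$ horizontally and vertically, so they meet there. Their parts between $0$ and a meeting point form a loop, which is homotopic to $\partial\Delta_m$ in a thin neighborhood of $I\cup I'$. Its winding numbers about $u_T$ and $v_T$ differ. So $\sigma$ cannot join two fixed small neighborhoods of $u_T$ and $v_T$. The lemma follows, because $f_s$ converges uniformly near $u$ and $v$.
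\end{proof}

\begin{lemma}\label{l:loop}
Let $x\in\C$ and $\eta>0$. There is a program whose hull contains a Jordan curve in $B(x,\eta)$ surrounding $x$. If $x\ne0$, we can also arrange that $x\notin L^\Pi$, and that $F$ is bounded away from $0$ on the component of $\C\setminus L^\Pi$ containing $x$.
\end{lemma}
\begin{proof}
If $x\ne0$, a short initial wait lets us assume $x\notin\w\R$. Let $M$ be large. After a first jump, the driving point $\ell$ will wait only at $\pm M\w$. Let $g_t$ solve $\dot g=2/(g-\ell)$ near $x$, ignoring that a jump may pass over $g$. While $g$ stays in a bounded set,
$$\dot g=\mp\frac2M(\overline\w+o(1)),\qquad\partial_t\arg g'=\frac{2}{M^2}(\im\w^2+o(1))\qquad(M\to\infty).$$
So $g_t(x)$ moves transversally to $\w\R$, in the direction that we choose, and $\arg g_t'(x)$ is strictly monotone. Switch sides only when $g_t(x)\notin\w\R$. Within time $O(M)$ we can make $g_t(x)$ cross $\w\R$ at two times $0<t_1<t_2$. Between them $\arg g_t'(x)$ changes by a nonzero amount of size $O(1/M)$. Hence the curves $g_{t_1}^{-1}(\w\R)$ and $g_{t_2}^{-1}(\w\R)$ are transversal at $x$, and the two crossing times are local coordinates near $x$.

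At each of the four times $t_j\pm\eps$, insert a jump to the opposite waiting place and back. This does not change $g$, and it puts the four curves $g^{-1}_{t_j\pm\eps}(\w\R)$, near $x$, into the hull. For small $\eps$ they bound a small quadrilateral around $x$. If $x\ne0$, then $g_t(x)$ is off the line at every jump, so $x\notin L^\Pi$. Finally, $|F|=|g-\ell|\ge M/2$ in the quadrilateral.
\end{proof}

\subsection{Cutting all paths}
Fix $\delta\in(0,1)$. Let $D\subset\hC\setminus\{0\}$ be conformally equivalent to $\D$, and let $\gamma$ be the geodesic in $D$ from $x\ne\infty$ to $y$. We say that $(D,x,y)$ is \emph{exposed at scale $r$} if
$$\dist(0,\gamma)=r\qquad\text{and}\qquad\diam\gamma\ge\delta|x|.$$
Here $\diam\gamma=\infty$ if $\infty\in\gamma$. A driving function \emph{cuts} the triple if its final left hull meets every path from $x$ to $y$ in $D$.

\begin{prop}\label{p:cut}
There is a finite list of tubes, depending only on $\delta$ and $\w$, with the following property. For every triple exposed at scale $1$ one can choose a first tube from the list. For every driving function in it, one can then choose a second tube from the list, such that every continuation with increments in the second tube cuts the triple.
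\end{prop}
\begin{proof}
The first tube will force all paths through a small ball, and the second will separate that ball from the image of $x$.

We have $|x|\ge1$. By Lemma \ref{l:GH} with $b=0$, every path from $x$ to $y$ in $D$ meets $\overline B(0,C_0)$ and has diameter at least $\delta/C_0$. By compactness it is enough to find a finite list that works for all $x$ in some neighborhood of a given point $x_0\in\{|x|\ge1\}\cup\{\infty\}$.

We claim that there is a program $\Pi$ with $x_0\notin L^\Pi$ such that the component $V$ of $\hC\setminus L^\Pi$ containing $x_0$ satisfies
\begin{equation}\label{e:V}
V\text{ contains no path as above},\qquad 0\notin\overline{F(V)}.
\end{equation}
For finite $x_0$, use Lemma \ref{l:loop} with $\eta<\delta/(2C_0)$. For $x_0=\infty$, use Lemma \ref{l:loop} at the origin, rescaled so that the Jordan curve surrounds $\overline B(0,C_0)$. Follow this by a program whose right hull contains a Jordan curve around $0$. Such a program exists by duality and Lemma \ref{l:loop} for $i\w$. This proves the claim.

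The compact set $E=\partial F(V)\subset R^\Pi$ contains neither $0$ nor $F(x_0)$. By Lemma \ref{l:sep} and compactness, there are $\eta>0$, a neighborhood $N$ of $F(x_0)$, and finitely many tubes, such that for each $v\in E$ one of them separates $B(v,\eta)$ from $N$. These are the second tubes.

Choose $\eps<\eta/(4C_0)$ so small that $x_0$ lies in $V'=\{u\in V:\dist(F(u),E)>\eps\}$. This set is relatively compact in $V$. By Lemma \ref{l:approx}, there are a neighborhood $N_0\subset V'$ of $x_0$ and a tube in which the final map $f$ and right hull $R$ satisfy
$$f(N_0)\subset N,\qquad|f-F|<\eps\text{ on }\partial V',\qquad\dist(v,R)<\eps\text{ for all }v\in E.$$
This is the first tube.

Let $x\in N_0$, and take a driving function in the first tube, with final left hull $L$. If it cuts the triple, any second tube will do. Otherwise $f(x)$ and $f(y)$ lie in one component $D'$ of $f(D\setminus L)$. This component is simply connected, because $L\cup(\hC\setminus D)$ is connected. Let $\gamma'$ be its geodesic from $f(x)$ to $f(y)$. By \eqref{e:V}, the path $f^{-1}(\gamma')$ meets $\partial V'$. So there are $v\in E$ and $b\in R$ with $\dist(v,\gamma')<2\eps$ and $|b-v|<\eps$. By Lemma \ref{l:GH}(i), every path from $f(x)$ to $f(y)$ in $D'$ meets $B(b,3C_0\eps)\subset B(v,\eta)$. Since $f(x)\in N$, the second tube associated with $v$ cuts all these paths.
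\end{proof}

We will attempt many such cuts during overlapping time intervals. The following formulation is suited to this.

\begin{lemma}\label{l:trial}
There are $p_0,T_0,C>0$, depending only on $\Sigma$ and $\delta$, with the following property. Let $\tau$ be a stopping time, and let $(D,x,y)$ be an $\cF_\tau$-measurable triple that is exposed at scale $r$. Then there is a continuous martingale $(N_t)_{t\ge\tau}$ with values in $[0,1]$ such that
\begin{enumerate}[(i)]
\item $N_\tau=p_0$ and $d\langle N\rangle_t\le Cr^{-2}dt$;
\item $N$ is constant after $\tau'=\tau+T_0r^2$;
\item $N_{\tau'}=0$ if some path in $D\setminus L_{\tau,\tau'}$ joins $x$ to $y$.
\end{enumerate}
\end{lemma}
\begin{proof}
By scaling and the strong Markov property, take $\tau=0$ and $r=1$. For each tube in the list choose a $[0,1]$-valued functional $\Psi_j$ that is Lipschitz for the uniform norm and positive exactly on that tube. Multiplying by constants, we may assume that they all have the same mean $\sqrt{p_0}>0$. By the Clark--Ocone formula, the martingales $\E[\Psi_j(\lambda)\mid\cF_t]$ have bounded integrands.

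Let $\Psi$ be the functional of the first tube, multiplied by the functional of the second tube evaluated at the subsequent increments. As second tube we take the earliest one in the list that works, or a fixed one if the first tube was not followed. Then $N_t=\E[\Psi\mid\cF_t]$ has the required properties.
\end{proof}

\section{The hull at a fixed time}\label{s:fixed}

Let $d_t(z,w)$ be the hyperbolic distance (of curvature $-1$) in $\Omega_t$. We set $d_t(z,w)=\infty$ unless $z$ and $w$ lie in the same component of $\Omega_t$.

\begin{prop}\label{p:tail}
There is $c=c(\Sigma)>0$ such that for every $M\ge1$, all $z,w\in B(0,M)$ and all $n\ge1$,
$$\int_0^1\P\Big(n\le d_t(z,w)<\infty,\ \max_{[0,1]}|\lambda|\le M\Big)\,dt\le C_Me^{-cn}.$$
\end{prop}

We divide time into steps, each of which adds a bounded amount to an upper bound for $d_t$. Then we show that $z$ and $w$ are unlikely to remain connected after many steps. We may assume that $z$ and $w$ are distinct and nonzero.

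\subsection{The steps}
Let $\cC_t$ be the infimum of $\int|\nabla u|^2$ over Lipschitz functions $u$ that have compact support in $\Omega_t$ and equal $1$ on some path from $z$ to $w$. This is a conformal invariant. Suppose $d=d_t(z,w)<\infty$. By Gr\"otzsch's theorem \cite[Sections II.1--II.2]{LV}, the geodesic is an optimal path and $\cC_t=2\pi/\mu(\tanh(d/2))$. Here the Gr\"otzsch function $\mu$ satisfies $\mu(\rho)\mu(\sqrt{1-\rho^2})=\pi^2/4$ and $\mu(\rho)\ge\log(1/\rho)$. So $\cC_t\ge\frac8\pi\log\cosh(d/2)$, and therefore
\begin{equation}\label{e:Gr}
d_t(z,w)\le\cC_t+2 .
\end{equation}
If $d_s(z,w)<\infty$, let $D_s$ be the component of $f_s(\Omega_s)$ containing $f_s(z)$, and let $\gamma_s$ be its geodesic from $f_s(z)$ to $f_s(w)$. Then
\begin{equation}\label{e:sub}
\cC_t\le\cC_s+10\quad\text{if a round annulus of ratio $2$ separates $\gamma_s$ from $L_{s,t}$.}
\end{equation}
To see this, take the minimum of a nearly optimal function for $\gamma_s$ and a logarithmic cutoff in the annulus, and note that $2\pi/\log2<10$.

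Let $\delta_1<1/100$ and $\eta$ be small constants, and put $\delta=\delta_1/(4C_0)$. Let $\tau_0$ be the first time that $\osc(0,\cdot)=\min(|z|,|w|)/8$. By \eqref{e:size} and the same cutoff, $\cC_{\tau_0}\le10$. Given $\tau_k<\infty$, put
$$x_k=f_{\tau_k}(z),\qquad r_k=\dist(0,\gamma_{\tau_k}),\qquad\ell_k=\diam\gamma_{\tau_k}.$$
Step $k$ is the interval $[\tau_k,\tau_{k+1}]$, defined as follows.

\emph{Type I: $\ell_k\ge\delta|x_k|$.} The triple $(D_{\tau_k},x_k,f_{\tau_k}(w))$ is exposed at scale $r_k$. Let $\tau_{k+1}$ be the first time that $\osc(\tau_k,\cdot)=r_k/8$. During the step, $L_{\tau_k,t}\subset\overline B(0,r_k/2)$. Call the step \emph{bad} if it is shorter than $\eta r_k^2$.

\emph{Type II: $\ell_k<\delta|x_k|$.} Let $Y,S$ refer to the flow $f_{\tau_k,\cdot}$ of the point $x_k$. Let $\tau_{k+1}$ be the first time that $\ell_kY=\delta_1$ or $\ell_k\int Y\,dS=1/100$, and call the step \emph{bad} in the second case. If neither happens before $T_z$, all later $\tau_j$ are infinite. By Lemma \ref{l:lin}(ii), $L_{\tau_k,t}$ misses $\overline B(x_k,2\ell_k)$ as long as $t\le\tau_{k+1}$ and $t<T_z$.

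In both cases \eqref{e:sub} applies. So $z$ and $w$ are connected at every finite $\tau_k$, and by \eqref{e:Gr},
\begin{equation}\label{e:steps}
10n+12<d_t(z,w)<\infty\quad\text{implies}\quad\tau_n\le t.
\end{equation}
By Brownian scaling and the second bound in Lemma \ref{l:one}, we can fix $\eta$ and $\delta_1$ so that each step is bad with conditional probability at most $1/16$. A completed step that is not bad is called \emph{good}.

A good step of type II is followed by a step of type I. Indeed, write $f=f_{\tau_k,\tau_{k+1}}$. The path $f^{-1}(\gamma_{\tau_{k+1}})$ joins the endpoints of $\gamma_{\tau_k}$ in $D_{\tau_k}$. By Lemma \ref{l:GH}(ii) with $b=0$, its diameter is at least $\ell_k/C_0$. So it contains a point $u$ with $|u-x_k|=\ell_k/(2C_0)$. By Lemma \ref{l:lin}(ii),
$$\ell_{k+1}\ge|f(u)-f(x_k)|\ge\frac{\ell_k|f'(x_k)|}{4C_0}=\delta|x_{k+1}|.$$

\subsection{Proof of Proposition \ref{p:tail}}
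By \eqref{e:steps}, it suffices to prove the estimate for the event that $\tau_n\le t$, $d_t(z,w)<\infty$ and $\max_{[0,1]}|\lambda|\le M$, with $n$ large.

Outside an event of probability $e^{-cn}$, at most $n/8$ of the first $n$ steps are bad. If this holds and $\tau_n<\infty$, then the number $n'$ of good steps of type I among them satisfies $n\le2n'+n/4+1$. So $n'\ge n/4$.

A step $k$ of type I has \emph{level} $j_k\in\Z$, where $2^{-j_k-1}<r_k\le2^{-j_k}$, and \emph{window} $I_k=[\tau_k,\tau_k+T_04^{-j_k})$. \emph{Mark} it if $\tau_k$ does not lie in the window of an earlier marked step of the same level. This is decided at time $\tau_k$, and marked windows of the same level are disjoint. Each window contains the starting times of at most $4T_0/\eta+1$ good steps of its level. Hence at least $m=\lfloor c_1n\rfloor$ of the first $n$ steps are marked, where $c_1=c_1(\Sigma)>0$.

From now on $k$ runs over the first $m$ marked steps, or over all of them if there are fewer. At each of them start the martingale $N^k$ of Lemma \ref{l:trial}, and let
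$$X_t=\sum_{k:\ \tau_k\le t}(p_0-N_t^k).$$
This is a continuous martingale with $X_0=0$. The windows that contain a given time have distinct levels. Therefore
$$\langle X\rangle_\infty\le C\int_0^\infty\Big(\sum_{k:\ t\in I_k}2^{j_k}\Big)^2dt\le4C\int_0^\infty\sum_{k:\ t\in I_k}4^{j_k}\,dt\le4CT_0m .$$
So $\sup_tX_t<p_0m/2$ outside an event of probability $e^{-cm}$.

Suppose that neither exceptional event occurs and that $\max_{[0,1]}|\lambda|\le M$. Let $t\in[\tau_n,1]$ satisfy $d_t(z,w)<\infty$. Then $N^k_t=0$ for every window that has ended by time $t$. Since $X_t<p_0m/2$ and $N^k\le1$, more than $p_0m/2$ windows contain $t$. Their levels are distinct. They are also at least $-C_M$, because $r_k\le|x_k|\le9M$ by \eqref{e:size}. Thus $t$ lies in a window of level at least $p_0m/2-C_M$. The total length of such windows is at most $C_Mm2^{-p_0m}$. Fubini's theorem completes the proof. \qed

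\subsection{Proof of Theorem \ref{t:curve}}\label{s:regular}
Fix an integer $M\ge1$ and work on the event $\max_{[0,1]}|\lambda|\le M$. Then $L_1\subset\overline B(0,4M)$. Let $K=\max(1,10/c)$, with $c$ from Proposition \ref{p:tail}. Call $t\in(0,1]$ \emph{$n$-regular} if, for all $k\ge n$ and all $z,w\in2^{-k}\Z^2\cap B(0,20M)$, the distance $d_t(z,w)$ is either infinite or at most $Kk$.

There are $O(16^k)$ such pairs for each $k$. So the set of times that are not $n$-regular has expected measure at most $C_M2^{-10n}$. By Markov's inequality and the Borel--Cantelli lemma, almost surely
\begin{equation}\label{e:regular}
\text{the times that are not $n$-regular have measure less than $4^{-n}$, for all large $n$.}
\end{equation}
Write $\rho_t(z)=\dist(z,L_t)$. Let $t$ be $n$-regular, and let $z,w\in B(0,10M)$ lie in one component of $\Omega_t$. Replacing them by nearby lattice points gives
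\begin{equation}\label{e:growth}
d_t(z,w)\le K\Big(n+3+\log_2^+\frac1{\min(\rho_t(z),\rho_t(w))}\Big)+2 .
\end{equation}
By \eqref{e:regular} and Fubini's theorem, there is a deterministic $t$ for which \eqref{e:growth} almost surely holds with some $M$ and $n$. By scaling it is enough to treat this $t$.

We pass from \eqref{e:growth} to H\"older continuity as in \cite{BP}. Let $D$ be a bounded component of $\Omega_t$, let $z_0$ maximize $\rho_t$ in $D$, and let $\psi:\D\to D$ be conformal with $\psi(0)=z_0$. We have $d_t(z_0,\psi(u))\ge-\log(1-|u|)$. So \eqref{e:growth} gives $\rho_t(\psi(u))\le C(1-|u|)^h$, where $h=(\log2)/K$ and the random constant $C$ does not depend on $D$. By Koebe's theorem,
$$|\psi'(u)|\le\frac{4\min\big(\rho_t(z_0),\,C(1-|u|)^h\big)}{1-|u|}.$$
Hence $\psi$ is $h$-H\"older, and $\diam D\le C\rho_t(z_0)^{1/2}$. For the unbounded component, the same argument with any finite base point in $B(0,10M)$ gives $|\psi'(u)|\le C(1-|u|)^{h-1}$ near $\partial\D$. This proves (i).

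For each $\eps>0$, only finitely many bounded components contain a disc of radius $\eps$. By the diameter bound, only finitely many have diameter greater than $\eps$. Each component has a locally connected boundary, by (i). A compact subset of the sphere with these two properties is locally connected (\cite[Chapter VI]{Why}; see also \cite[Lemma 19.5]{Mil}). Since $L_t$ is connected, it is a continuous image of $[0,1]$ by the Hahn--Mazurkiewicz theorem. \qed

\section{The hull at all times}\label{s:all}

We first give a deterministic criterion: the hull is locally connected unless the flow collapses macroscopic paths to the singularity. Then we use the regular times of Section \ref{s:regular} to rule out such a collapse.

\subsection{A criterion for local connectivity}

\begin{lemma}\label{l:crit}
Let $\lambda$ be continuous on $[0,t]$. Suppose that for every $\eps>0$ there is $\eta>0$ such that
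$$\max_\sigma|f_s|\ge\eta\quad\text{for all $s\le t$ and all paths $\sigma\subset\C\setminus L_t$ with $\diam\sigma\ge\eps$}.$$
Then $L_t$ is locally connected.
\end{lemma}
\begin{proof}
If the continuum $L_t$ is not locally connected, there is a closed round annulus $A$ whose boundary circles are joined by infinitely many components of $L_t\cap A$. Let $\eps$ be a third of the width of $A$, and let $\eta$ be given by the hypothesis. Choose $0=s_0<\dots<s_m=t$ with $L_{s_k,s_{k+1}}\subset B(0,\eta/4)$ for all $k$.

Each $f_{s_k}(A\setminus L_{s_k})$ has finite area. By Fubini's theorem there are a concentric circle $O\not\ni0$ in the open middle third of $A$, and an integer $M$, such that each $f_{s_k}(O\setminus L_{s_k})$ has length at most $M\eta/4$.

For any $N$ we can find disjoint polygonal arcs $\sigma_1,\dots,\sigma_N\subset A\setminus L_t$, transversal to $O$, that cut $A$ into $N$ sectors, each containing one of the above components. Lift the sectors to the universal cover of $A$, where they are ordered like the integers. For an arc $I\subset O$, let $n(I)$ be the number of sectors met by a lift of $I$. We claim that
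\begin{equation}\label{e:run}
\text{if $I$ misses $L_{s_k}$, then some arc $I'\subset I$ misses $L_{s_{k+1}}$ and has $n(I')\ge\tfrac12\big(\tfrac{n(I)}M-1\big)$.}
\end{equation}
An arc that misses $L_t$ cannot cross a whole sector, so it has $n(I)\le2$. Start with $O$ minus a point, for which $n(I)\ge N$, and apply \eqref{e:run} $m$ times. This bounds $N$ in terms of $m$ and $M$, a contradiction.

To prove \eqref{e:run}, write $f=f_{s_k}$. Divide $I$ into at most $M$ arcs whose images have length at most $\eta/4$. One of them, $I_1$, has $n(I_1)\ge n(I)/M$. It suffices to show that all points of $I_1\cap L_{s_{k+1}}$ lie in one lifted sector. Indeed, at least half of the other sectors met by $I_1$ then lie on one side of it, and a subarc of $I_1$ meets these without entering that sector.

Suppose that $u,v\in I_1\cap L_{s_{k+1}}$ lie in different lifted sectors. Then the arc $[u,v]\subset I_1$ has nonzero intersection number with some $\sigma_j$. Also $f([u,v])\subset B(0,\eta/2)$. Consider the components of $\sigma_j\cap\{|f|<\eta\}$ that meet $[u,v]$. By hypothesis they have diameter at most $\eps$, so they do not reach $\partial A$. Their images are therefore crosscuts of $B(0,\eta)$. One of these has nonzero intersection number with $f([u,v])$, and so it separates $f(u)$ from $f(v)$ in $B(0,\eta)$. But $f(u)$ and $f(v)$ belong to the connected set $L_{s_k,s_{k+1}}\subset B(0,\eta)$, which $f(\sigma_j)$ avoids. This is a contradiction.
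\end{proof}

\subsection{Proof of Theorem \ref{t:all}}
We follow a lattice of points under the forward flow, as is done for ordinary SLE in \cite{Yuan}.

\begin{lemma}\label{l:grid}
Almost surely the following holds for all large $n$, all $z\in n^{-3}\Z^2$ with $0<|z|\le n$, and all $r<T_z$ with $|f_r(z)|\le2^{-n/3}$.
\begin{enumerate}[(i)]
\item If $\chi_2<0$, then $\rho_r(z)\le n^{-3}$.
\item If $\chi_2>0$, then $\sup_{r\le u<T_z}Y_u(z)+\int_r^{T_z}Y\,dS\le1/n$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a given $z$, each assertion below fails with probability at most $Ce^{-cn}$. This is enough, since the number of points is polynomial in $n$.

The maximal inequality for $M^{0,-1}$ shows that $|f|>2^{-n/3}$ as long as $S\le c_1n$, for a small constant $c_1>0$. So $S_r(z)\ge c_1n$. Next choose $p$, with the same sign as $\chi_2$, such that $\Lambda(p,-p)<0$. Apply the maximal inequality to $M^{p,-p}$. For a small $c_2>0$ and all times with $S\ge c_1n$, it gives $Y\le e^{-c_2S}$ if $\chi_2>0$, and $Y\ge e^{c_2S}$ if $\chi_2<0$. The first bound implies (ii). The second implies (i), by Lemma \ref{l:lin}(i).
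\end{proof}

By scaling it suffices to consider $t\le1$. Fix an integer $M$ with $\max_{[0,1]}|\lambda|\le M$, and assume that \eqref{e:regular} and Lemma \ref{l:grid} hold. Suppose that some $L_t$ is not locally connected. By Lemma \ref{l:crit}, there are $\eps>0$, times $s_j\le t$, and paths $\sigma_j\subset\C\setminus L_t$ whose endpoints are at least $\eps$ apart, such that
\begin{equation}\label{e:collapse}
\max_{\sigma_j}|f_{s_j}|\to0.
\end{equation}
We may assume that $s_j\to s$. By \eqref{e:size}, $s>0$. Fix a large $n$, and use \eqref{e:regular} to choose an $n$-regular time $r\in(s-4^{-n},s)$. By \eqref{e:size} and the H\"older continuity of $\lambda$, we have $s_j>r$ and $f_r(\sigma_j)\subset B(0,2^{-n/2})$ for all large $j$.

Let $\gamma_j$ be the geodesic of $\Omega_r$ with the same endpoints as $\sigma_j$. Apply Lemma \ref{l:GH}(ii) with a point $b\in R_r$ of modulus at least $\sqrt{2r}$. It gives $f_r(\gamma_j)\subset B(0,3C_02^{-n/2})$. In particular $\gamma_j\subset B(0,9M)$, by \eqref{e:size}.

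We claim that $\gamma_j$ contains a point $\zeta_j$ with $\rho_r(\zeta_j)\ge n^{-2}$. By \eqref{e:growth}, the points of $\gamma_j$ with $2^{-k-1}<\rho_r\le2^{-k}$ lie on an arc of hyperbolic length at most $C(n+k)$. Where $\rho_r$ is small compared with $\diam L_r\geq\sqrt{2r}$, the hyperbolic density is at least $c/\rho_r$. So these points form a set of Euclidean length at most $C(n+k)2^{-k}$. If the claim failed, summing over $k$ would bound the length of $\gamma_j$ by $C/n<\eps$, which is impossible.

Let $z_j\in n^{-3}\Z^2$ be a lattice point nearest to $\zeta_j$. By Koebe distortion,
$$\rho_r(z_j)\ge n^{-2}/2,\qquad|f_r(z_j)|\le2|f_r(\zeta_j)|\le2^{-n/3},\qquad|f_r(z_j)-f_r(\zeta_j)|\le|f_r'(z_j)|.$$
If $\chi_2<0$, this contradicts Lemma \ref{l:grid}(i).

Suppose that $\chi_2>0$. By Koebe's theorem for $f_r^{-1}$, there is a point of $R_r$ within distance $4\rho_r(z_j)|f_r'(z_j)|\le40M|f_r'(z_j)|$ of $f_r(z_j)$. Apply Lemma \ref{l:GH}(i) at that point. It gives $u_j\in\sigma_j$ with
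$$|f_r(u_j)-f_r(z_j)|\le C_M|f_r'(z_j)|.$$
By Lemma \ref{l:grid}(ii), the quantity $J$ for the flow $f_{r,\cdot}$ of the point $f_r(z_j)$ is at most $1/(n|f_r'(z_j)|)$. Since $n$ is large, Lemma \ref{l:lin}(ii) applies to this flow. Hence
$$T_{z_j}=T_{u_j}>t\qquad\text{and}\qquad|f_{s_j}(z_j)|\le2|f_{s_j}(u_j)|.$$
The right side tends to $0$ by \eqref{e:collapse}. But $n$ is fixed, so the points $z_j$ range over a finite subset of $\Omega_t$. On such a set $|f_u|$ is bounded below for $u\le t$. This contradiction proves the theorem. \qed

\end{document}
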